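# Motohashi's formula in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and every number field, we prove an exact identity between a moment of three central $L$-values over the spectrum of $\mathrm{GL}_{n+1}$ and a moment of four central $L$-values over the spectrum of $\mathrm{GL}_n$. It holds for all Schwartz functions on $M_{n+1}(\mathbb A)$, and all degenerate terms are determined. The corresponding identity for $n=1$ is Motohashi's formula in the form proved by Wu. We deduce a level-aspect asymptotic formula and the simultaneous non-vanishing of three central values on $\mathrm{GL}_{n+1}$.

## 1. Introduction

**Known results.** Motohashi's formula [Mo] relates the cubic moment of $\mathrm{GL}_2$ $L$-functions to the fourth moment of $\mathrm{GL}_1$ $L$-functions. After work of Michel–Venkatesh [MV] and Nelson [N], Wu [W1] proved it over any number field as an identity of tempered distributions on $M_2(\mathbb A)$.

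Later generalizations change the $L$-functions or the torus. They are due to Kwan [K], Humphries–Khan [HK], Wu [W2], Blomer–Jana–Nelson [BJN] and Yang [Y2, Y3]. These formulas of Motohashi type all exchange the spectrum of $\mathrm{GL}_2$ with a family of Hecke characters.

In higher rank, the closest results are the following.

- Jana–Nunes [JN] and Miao [Mi] prove reciprocity formulas with the same group on both sides.
- Dobrowolski–Jana–Nunes [DJN] prove a partial reciprocity between $\mathrm{GL}_n$ and $\mathrm{GL}_2$. Its dual side contains periods that are not expressed as $L$-values.
- Yang [Y1] expresses the moment of $L(\frac12,\pi\times\sigma_1)L(\frac12,\tilde\pi\times\sigma_2)$ over $\mathrm{GL}_{n+1}$ by orbital integrals. His Theorem C gives simultaneous non-vanishing of two Rankin–Selberg values, under hypotheses on the conductors and a local component of the fixed representations.

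**What is new.** Let $n\ge2$, and let $\sigma_1,\sigma_2$ be cuspidal representations of $\mathrm{GL}_n$. Theorem 1 is an exact identity of the shape

$$
\begin{aligned}
&\int_{\pi\text{ on }\mathrm{GL}_{n+1}}L(\tfrac12,\pi)L(\tfrac12,\pi\times\sigma_1)L(\tfrac12,\tilde\pi\times\sigma_2)\,h(\pi)\,d\pi+\cdots\\
&\quad=\int_{\tau\text{ on }\mathrm{GL}_n}L(\tfrac12,\tau)L(\tfrac12,\tau\times\sigma_1)L(\tfrac12,\tilde\tau\times\sigma_2)L(\tfrac12,\eta\omega_\tau)\,\tilde h(\tau)\,d\tau+\cdots .
\end{aligned}\tag{1.1}
$$

Here $\pi$ has fixed central character, $\omega_\tau$ is the central character of $\tau$, and $\eta$ is fixed. For $n=1$ these are exactly the moments in [W1]. Thus we extend Wu's main theorem to every rank, unconditionally and with the same class of test functions. To my knowledge, no such identity was known for any $n\ge2$.

The use of the Godement–Jacquet kernel comes from [W1]. The new obstacle is that the poles of $L(s,\pi)$ now meet infinitely many Eisenstein families, of dimension up to $n$. Proposition 7 handles them all at once by an approximation at one finite place. As in [W1], the weights $h,\tilde h$ are both given in terms of one Schwartz function. We do not compute a kernel for the transform $h\mapsto\tilde h$.

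## 2. Statements

### 2.1. Notation

Let $F$ be a number field with adele ring $\mathbb A$, and let $\psi$ be a non-trivial character of $F\backslash\mathbb A$. Put $G_m=\mathrm{GL}_m$, $[G_m]=G_m(F)\backslash G_m(\mathbb A)$ and $|g|=|\det g|_{\mathbb A}$. The upper unipotent group $N_m$ carries the usual generic character $\psi$.

Additive measures are self-dual, and $\widehat\Psi(\xi)=\int\Psi(\xi')\psi(\operatorname{tr}\xi\xi')\,d\xi'$, also for rectangular matrices. Fix Haar measures on the $G_m(\mathbb A)$, and define fibre integrals by $\int_{[G_m]}=\int_0^\infty\int_{|g|=t}\frac{dt}t$. For $m=1$ the fibres are to have volume one.

Let $\mathcal X$ be the group of unitary Hecke characters, with the dual measure. For a quasi-character, write $|\chi|=|\cdot|^{\Re\chi}$. Fix a section $\mathbb R_+\subset F_\infty^\times$ of $|\cdot|$. A unitary representation is *normalized* if its central character is trivial on $\mathbb R_+$.

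For a function $k$ on $[G_m]^2$, put
$$\mathbf Wk(x,y)=\int_{[N_m]^2}k(u_1x,u_2y)\,\psi(u_1)^{-1}\psi(u_2)\,du_1du_2 .$$

### 2.2. The completed spectrum

For $\chi\in\mathcal X$, let $\Pi_m(\chi)$ be the generic spectrum of $L^2([G_m],\chi)$, with Plancherel measure $d\pi$. It consists of representations induced from unitary cuspidal data. We identify vectors with their Eisenstein series. For $a\in\mathbb C$, put $\Pi_m(\chi|\cdot|^{ma})=\Pi_m(\chi)\otimes|\cdot|^a$, and write $\Re\pi=\Re a$ for its members.

For $\Psi\in\mathcal S(M_m(\mathbb A))$, define
$$\pi(\Psi)=\int_{G_m(\mathbb A)}\Psi(g)|g|^{m/2}\pi(g)\,dg,\qquad K_\pi(\Psi;x,y)=\sum_e(\pi(\Psi)e)(x)\,e^\vee(y).$$
Here $e,e^\vee$ run over dual orthogonal bases. The first expression is the Godement–Jacquet integral for $L(\frac12,\pi)$, continued in $a$. Its functional equation [GJ] reads
$$K_\pi(\Psi;x,y)=K_{\tilde\pi}(\widehat\Psi;y,x).\tag{2.1}$$

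Only the product $K_\pi\,d\pi$ is intrinsic. We scale inner products so that cuspidal representations have mass one. For $m\ge3$, we also arrange that $d\pi=d\lambda/2\pi i$ on each line $\tau|\cdot|^\lambda\boxplus\mu|\cdot|^{-(m-1)\lambda}$ with $\tau$ cuspidal on $G_{m-1}$.

For $m\ge2$, define two *boundary families*, with measure $d\rho$:
$$\Pi_m^\pm(\chi)=\{\rho\boxplus|\cdot|^{\pm1/2}:\rho\in\Pi_{m-1}(\chi|\cdot|^{\mp1/2})\}.$$
Put $X_0=\binom{0}{1_{m-1}}$ and $Y_0=(1_{m-1}\ \ 0)$. Let $Q_1,Q_2\subset G_m$ be the stabilizers of the column space of $X_0$ and of the row space of $Y_0$. For $\pi=\rho\boxplus|\cdot|^{-1/2}$ with $\Re\rho$ large, set
$$K_\pi(\Psi;x,y)=|x^{-1}y|^{m/2}\sum_{\gamma_i\in Q_i(F)\backslash G_m(F)}K_{\rho|\cdot|}\big(g\mapsto\Psi(x^{-1}\gamma_1^{-1}X_0gY_0\gamma_2y);1,1\big).\tag{2.2}$$
This is an Eisenstein series for $\pi$ in $x$ and for $\tilde\pi$ in $y$. On $\Pi_m^+$, define $K_\pi$ by (2.1).

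In all cases put $W_\pi(\Psi)=\mathbf WK_\pi(\Psi)$. On the boundary families, we continue $W_\pi$ in the twist of $\rho$ by the convergent formula in the proof of Lemma 6. Finally, put
$$\Pi_m^*(\chi)=\Pi_m(\chi)\sqcup\Pi_m^+(\chi)\sqcup\Pi_m^-(\chi),\qquad\mathcal X^*=\mathcal X\sqcup\{|\cdot|^{1/2},|\cdot|^{-1/2}\}.$$
The two extra points of $\mathcal X^*$ have mass one.

### 2.3. The formula

Let $n\ge2$ and $G=G_{n+1}$, and embed $H=G_n$ in the upper left corner. Fix a normalized Hecke character $\omega^0$, normalized cuspidal representations $\sigma_1^0,\sigma_2^0$ of $H$, and smooth vectors $\varphi_j^0\in\sigma_j^0$. For $s=(s_0,s_1,s_2)\in\mathbb C^3$, write
$$\omega=\omega^0|\cdot|^{s_0},\qquad\sigma_j=\sigma_j^0|\cdot|^{s_j},\qquad\varphi_j=\varphi_j^0|\cdot|^{s_j},\qquad\eta=\omega\omega_1\omega_2^{-1},$$
where $\omega_j$ is the central character of $\sigma_j$. Let $W_1,W_2$ be the Whittaker functions of $\varphi_1,\varphi_2$ for $\psi^{-1},\psi$ respectively.

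For $\Psi\in\mathcal S(M_{n+1}(\mathbb A))$ and $\pi\in\Pi^*_{n+1}(\omega)$, put
$$I(\pi)=\iint_{(N_n(\mathbb A)\backslash H(\mathbb A))^2}W_\pi(\Psi;x,y)W_1(x)W_2(y)\,dx\,dy .$$
Suppose that $\Psi\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)=\Phi_A(A)\Phi_B(B)\Phi_C(C)\Phi_D(D)$, with $A$ of size $n$. Let $\varepsilon_n=(0,\dots,0,1)$. For $\tau\in\Pi_n^*(\chi)$, put
$$J(\tau)=\zeta(\Phi_D,\eta\chi)\iint W_\tau(\Phi_A;x,y)W_1(x)W_2(y)\,\widehat\Phi_B(\varepsilon_nx)\Phi_C(\varepsilon_ny)\,|xy|^{1/2}dx\,dy,$$
over the same domain. Here $\zeta(\Phi,\mu)=\int\Phi(z)\mu(z)|z|^{1/2}d^\times z$ is Tate's integral. At the extra points $|\cdot|^{1/2}$ and $|\cdot|^{-1/2}$ of $\mathcal X^*$, it stands for $\widehat\Phi(0)$ and $\Phi(0)$ respectively.

The integrals $I$ and $J$ converge for large $\Re s_1,\Re s_2$, and they are continued meromorphically in §5. The distribution $J(\tau)$ extends to all $\Psi$ by the kernel theorem.

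For $\pi\in\Pi_{n+1}$ and $\tau\in\Pi_n$, the unramified computations of [GJ, JS] show that $I(\pi)$ and $J(\tau)$ are the integrands of (1.1), with partial $L$-functions outside a finite set $S$. The weights $h,\tilde h$ are the same integrals taken over $F_S$, and they include the usual harmonic weights.

For a meromorphic function $f$ on the twists of $\tilde\sigma_1$ and $\sigma_2$, and for generic $s$, put
$$\mathcal R_\tau f(\tau)=\sum_{\sigma=\tilde\sigma_1,\,\sigma_2}\Big(\operatorname*{Res}_{\lambda=1/2}-\operatorname*{Res}_{\lambda=-1/2}\Big)f(\sigma|\cdot|^\lambda).$$

**Theorem 1.** *There is $\epsilon=\epsilon(n)>0$ such that, for $\max_j|\Re s_j|<\epsilon$ and all $\Psi\in\mathcal S(M_{n+1}(\mathbb A))$,*
$$\int_{\Pi^*_{n+1}(\omega)}I(\pi)\,d\pi+\mathcal R_\tau I(\tau\boxplus\omega\omega_\tau^{-1})=\int_{\mathcal X^*}\int_{\Pi_n^*(\mu\eta^{-1})}J(\tau)\,d\tau\,d\mu+n\,\mathcal R_\tau J(\tau).\tag{2.3}$$
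*The spectral integrals converge absolutely and are holomorphic in $s$. Both residue sums extend holomorphically to this region. In particular, (2.3) holds at $s=0$.*

### 2.4. Consequences

Now let $\omega,\sigma_1,\sigma_2$ be unitary. Let $S$ be a finite set of places, containing the infinite ones, outside which all data are unramified and $\Psi_v=1_{M_{n+1}(\mathfrak o_v)}$. Let $\varpi$ be an idele, trivial at $S$, that generates an integral ideal $\mathfrak q$ of norm $Q$. Put
$$\Psi_\varpi\begin{pmatrix}A&B\\C&D\end{pmatrix}=\Psi\begin{pmatrix}A&B\\\varpi^{-1}C&D\end{pmatrix}.$$
This selects forms of level $K_0(\mathfrak q)$ outside $S$. That subgroup has index $Q^{n+o(1)}$, so the error term below has square-root size.

**Corollary 2.** *Suppose that, at a finite place $v_0\in S$, the function $\Psi$ has a tensor factor that is a compactly supported cusp form on $G(F_{v_0})$. Then there are constants $c_1,c_2,c_3$, independent of $\mathfrak q$, such that*
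$$\sum_{\substack{\pi\text{ cuspidal}\\\omega_\pi=\omega}}I(\pi;\Psi_\varpi)=\mathrm{MT}+c_3\,(\omega\omega_1)(\varpi)\,Q^{-\frac{n-1}2}+O(Q^{-\frac n2}).$$
*Here $\mathrm{MT}=c_1+c_2(\omega_1\omega_2)(\varpi)$ if $\sigma_2\not\cong\tilde\sigma_1$, and $\mathrm{MT}=c_1\log Q+c_2$ otherwise.*

**Corollary 3.** *Let $\sigma_1,\sigma_2$ be any unitary cuspidal representations of $\mathrm{GL}_n(\mathbb A)$, and let $\omega,\nu\in\mathcal X$. Let $\pi_*$ be a supercuspidal representation of $\mathrm{GL}_{n+1}(F_{v_0})$ with central character $\omega_{v_0}$. Then there is a cuspidal $\pi$, with central character $\omega$ and $\pi_{v_0}\cong\pi_*$, whose completed $L$-functions satisfy*
$$\Lambda(\tfrac12,\pi\otimes\nu)\,\Lambda(\tfrac12,\pi\times\sigma_1)\,\Lambda(\tfrac12,\pi\times\sigma_2)\ne0 .$$
*Varying $\pi_*$ gives infinitely many such $\pi$.*

Compared with [Y1, Theorem C(1)], this has a third $L$-value and needs no hypothesis on $\sigma_1,\sigma_2$.

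## 3. Estimates for the kernels

Throughout, $m\le n+1$ and $\delta=1/(2(n+1)^2+2)$. By [LRS], the Satake parameters of a unitary cuspidal representation of $G_m$ satisfy
$$|\alpha_{i,v}|\le q_v^{1/2-2\delta}.\tag{3.1}$$

For $\xi\in\mathbb A^d$, put $\|\xi\|=\prod_v\max(1,|\xi_1|_v,\dots,|\xi_d|_v)$. For $g\in G_m(\mathbb A)$, put $\|g\|_G=\|(g,g^{-1})\|$. Let $\mathcal T_r$ be the Fréchet space of smooth functions on $G_m(\mathbb A)$, or on $G_m(\mathbb A)^2$, of a fixed level, all of whose right derivatives are $O(\|g\|_G^r)$.

If $W\in\mathcal T_r$ is a Whittaker function, then for diagonal $a$, for $k$ in the maximal compact subgroup, and for every $b$,
$$|W(ak)|\le p_b(W)\,\|a\|_G^r\prod_i\|a_i/a_{i+1}\|^{-b},\tag{3.2}$$
where $p_b$ is a continuous seminorm. To see this, differentiate along the simple root groups at the infinite places, and use the level at the finite places.

Consider a family of kernels indexed by $\pi^0|\cdot|^a$, with $\pi^0$ normalized. For boundary families, use the index $\rho$. Call the family *tame* on a range of $\Re a$ if it is holomorphic in $a$ and satisfies the following bound. On each compact part of the range there is an $r$ such that every continuous seminorm of the kernel in $\mathcal T_r$ is at most
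$$q(\pi^0)\,(1+|a|)^{O(1)}\,p(\Psi).$$
Here $p$ is a Schwartz seminorm, and $q$ is integrable over all normalized $\pi^0$, with all central characters taken together.

The first lemma uses an argument of Bernstein [B]. Let $\Delta=1-\sum X_i^2$ be the usual Laplacian. Let $e$ run over an orthonormal basis of $\Delta$-eigenvectors of the fixed level in $\pi^0$, with eigenvalues $\lambda_e$.

**Lemma 4.** *There is an $r$ such that, for every continuous seminorm $p$ on $\mathcal T_r$ and all large $k$,*
$$\int\sum_e\lambda_e^{-2k}p(e)^2\,d\pi^0<\infty .$$
*The integral is over the whole spectrum of $L^2(\mathbb R_+\backslash[G_m])$.*

*Proof.* For $X$ in the enveloping algebra and $k$ large, Sobolev's inequality gives $|X\phi(g)|\ll_X\|g\|_G^{r_0}\|\Delta^k\phi\|_2$, with $r_0$ independent of $X$. By Plancherel's theorem and duality,
$$\int\sum_e\lambda_e^{-2k}|Xe(g)|^2d\pi^0\ll_X\|g\|_G^{2r_0}.$$
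Multiply by $\|g\|_G^{-2r}$ with $r$ large, integrate over $G_m(\mathbb A)$, and apply Sobolev's inequality again. ∎

**Lemma 5.** *The family $K_\pi(\Psi)$, $\pi\in\Pi_m$, is tame for $\Re\pi\ne\pm\frac12$. If $\Psi$ vanishes on all matrices that are singular at some fixed place, it is tame for $\Re\pi\ne\frac12$.*

*Proof.* Let $\pi$ be induced from the cuspidal datum $\bigotimes\tau_i$, on a parabolic with nilradical $\mathfrak n$. In the compact picture, the kernel of $\pi(\Psi)$ at $(k_1,k_2)$ is the operator $(\bigotimes\tau_i)(\Phi)$, where, for block diagonal $g$,
$$\Phi(g)=\int_{\mathfrak n(\mathbb A)}\Psi(k_1^{-1}(g+u)k_2)\,du .$$
For one cuspidal block $\tau$ of size $d$, the continuation in [GJ] is
$$\tau(\Phi)=\int_{|g|\ge1}\Phi(g)|g|^{d/2}\tau(g)\,dg+\int_{|g|\ge1}\widehat\Phi(g)|g|^{d/2}\tau(g^{-1})\,dg .$$
If $d=1$ and $\tau=|\cdot|^w$, one adds $\widehat\Phi(0)/(w-\frac12)-\Phi(0)/(w+\frac12)$.

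Apply this in each block. Away from $\Re\pi=\pm\frac12$, it bounds the operator norm of $\pi(\Psi)$ by a Schwartz seminorm, uniformly in $\pi^0$. Under the additional hypothesis, the terms $\Phi(0)$ vanish.

Composing $\pi(\Psi)$ with $\Delta$ on either side replaces $\Psi$ by another Schwartz function, which is polynomial in $a$. Thus $\|\Delta^k\pi(\Psi)\Delta^k\|\le p(\Psi)(1+|a|)^{4k}$. Cauchy–Schwarz and Lemma 4 finish the proof. ∎

We need one observation about subspaces $V\subset F^m$. By the Bruhat decomposition, $V$ is $N_m(F)$-conjugate to a coordinate subspace. If that subspace omits the $j$-th basis vector, with $j\ge2$, it is fixed pointwise by the root group $(j-1,j)$, on which $\psi$ is non-trivial. Consequently:

> **(V)** In a sum over singular matrices, only the $N_m(F)$-orbit of the column space of $X_0$ contributes to $\mathbf W$. The same holds for row spaces and $Y_0$. In particular, matrices of rank at most $m-2$ do not contribute.

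The same argument applies to the sums in (2.2). The next proof uses Godement sections, as in Jacquet [J].

**Lemma 6.** *The family $W_\pi(\Psi)$, with $\pi=\rho\boxplus|\cdot|^{-1/2}$, continues to a tame family on $\Re\rho\ge-\delta$. For $\pi=\rho\boxplus|\cdot|^{1/2}$, the same holds on $\Re\rho\le\delta$.*

*Proof.* By (2.1), it suffices to prove the first assertion. Write $G'=G_{m-1}$. Choose $S$ such that $\Psi=\Psi_S\otimes\bigotimes_{v\notin S}1_{M_m(\mathfrak o_v)}$, and give $G'(\mathfrak o_v)$ volume one for $v\notin S$.

Grassmannians are compact. Hence there is a smooth compactly supported function $\beta$ on the full-rank matrices in $M_{m\times(m-1)}(F_S)$ with $\int_{G'(F_S)}\beta(Xh)\,dh=1$. Let $\Phi(X,Y)$ be $\beta(X)\Psi_S(XY)$ at $S$, and the indicator of integral pairs outside $S$. This is a Schwartz function.

We claim that
$$
\begin{aligned}
&K_{\rho|\cdot|}\big(g\mapsto\Psi(x^{-1}X_0gY_0y);1,1\big)\\
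&\quad=\frac1{L^S(\frac32,\rho)}\sum_{e\in\rho}\iint_{G'(\mathbb A)^2}\Phi(x^{-1}X_0h_1,h_2^{-1}Y_0y)\,e(h_1)e^\vee(h_2)\,|h_1h_2^{-1}|^{\frac{m+1}2}dh_1dh_2 .
\end{aligned}\tag{3.3}
$$
First require $X\in G_m(\mathfrak o_v)X_0$ for each $v\notin S$. Then $\Psi(XY)=\int\Phi(Xh,h^{-1}Y)\,dh$, which gives (3.3) without the $L$-factor. Dropping the requirement multiplies the $h_1$-integral by the unramified Godement–Jacquet integral $L^S(\frac32,\rho)$. This proves the claim.

Integration by parts gains any power of $\lambda_e^{-1}$. For large $\Re\rho$, we may therefore sum (3.3) over $\gamma_1,\gamma_2$ and integrate over $\rho$, with absolute convergence. Indeed, the sums run over rational $X,Y$ of full rank, and one unfolds each against an invertible minor and applies Lemma 4.

By (V), $W_\pi(\Psi;x,y)$ equals $|x^{-1}y|^{m/2}$ times the right side of (3.3) with two changes. The forms $e,e^\vee$ are replaced by their Whittaker functions, and the factor $\Phi$ is replaced by
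$$\iint_{(\mathbb A^{m-1})^2}\Phi\Big(x^{-1}\binom{uh_1}{h_1},\ (h_2^{-1}\ \ h_2^{-1}u')\,y\Big)\psi(u_1+u'_{m-1})\,du\,du' .$$
This is $|h_1|^{-1}|h_2|$ times a Schwartz function of four arguments: $h_1$, the first column of $h_1^{-1}$, $h_2^{-1}$, and the last row of $h_2$. Its bounds are polynomial in $\|x\|_G\|y\|_G$.

Let $a$ be the diagonal part of $h_1$ in the Iwasawa decomposition. We have rapid decay in the entries of $h_1$, in $a_1^{-1}$, and, by (3.2), in each $a_i/a_{i+1}$. Since $(\det a)^{-1}$ is a monomial in $a_1^{-1}$ and the $a_i/a_{i+1}$, the integrand decays faster than any power of $\|h_1\|_G$. The same holds for $h_2$, with $a_{m-1}$ in place of $a_1^{-1}$.

The double integral is thus entire in the twist of $\rho$. Derivatives in $x,y$ only change $\Phi$. Lemma 4 controls the sum over $e$ and the integral over $\rho$. Finally, (3.1) shows that $1/L^S(\frac32,\rho)$ is holomorphic and uniformly bounded for $\Re\rho\ge-\delta$. ∎

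## 4. The Godement–Jacquet kernel in the critical strip

For $\Psi\in\mathcal S(M_m(\mathbb A))$, put
$$\theta_\Psi(x,y)=|x^{-1}y|^{m/2}\sum_{\xi\in M_m(F)}\Psi(x^{-1}\xi y).$$
Poisson summation gives $\theta_\Psi(x,y)=\theta_{\widehat\Psi}(y,x)$. Let $\theta'_\Psi$ be the sum with $\xi=0$ omitted. For large $\Re\chi$, define
$$\mathcal E_\Psi(\chi;x,y)=\int_{[G_1]}\theta'_\Psi(x,zy)\chi(z)\,dz .$$
Up to polar terms that depend on $x,y$ only through $|x^{-1}y|$, this equals
$$\int_{|z|\ge1}\theta'_\Psi(x,zy)\chi(z)\,dz+\int_{|z|\le1}\theta'_{\widehat\Psi}(zy,x)\chi(z)\,dz .\tag{4.1}$$
Hence $\mathcal E_\Psi(\chi;x,y)=\mathcal E_{\widehat\Psi}(\chi^{-1};y,x)$. For $m\ge2$, the function $\mathbf W\mathcal E_\Psi(\chi)$ is entire and bounded in vertical strips.

**Proposition 7.** *For $m\ge2$ and $|\Re\chi|\le\frac12+\delta$,*
$$\mathbf W\mathcal E_\Psi(\chi)=\int_{\Pi_m^*(\chi)}W_\pi(\Psi)\,d\pi ,$$
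*with absolute convergence in $\mathcal T_r$ for some $r$.*

*Proof.* Convergence follows from Lemmas 5 and 6. Fix $x,y$. Write $E(\chi)$ for the left side, and write $\mathcal M(\chi)$ and $\mathcal B^\pm(\chi)$ for the integrals over $\Pi_m(\chi)$ and $\Pi_m^\pm(\chi)$. The function $\mathcal M$ is holomorphic off the lines $\Re\chi=\pm m/2$.

*Step 1: large $|\Re\chi|$.* Let $\chi=\chi^0|\cdot|^{ma}$ with $\Re a$ large. The invertible matrices contribute $|xy^{-1}|^a$ times the kernel of $\Psi|\cdot|^{m/2+a}$ on $L^2([G_m],\chi^0)$. Its Langlands expansion [MW2] converges by Lemma 4. The residual spectrum of $\mathrm{GL}_d$ is not generic [MW1], so applying $\mathbf W$ gives $\mathcal M(\chi)$.

Each matrix of rank $m-1$ is uniquely $\gamma_1^{-1}X_0\gamma Y_0\gamma_2$, with $\gamma_1,\gamma_2$ as in (2.2) and $\gamma\in G_{m-1}(F)$. Expand the sum over $\gamma$ spectrally on $G_{m-1}$. The central character there is $\chi|\cdot|^{m-1/2}$, so the representations that occur are the $\rho|\cdot|$ in (2.2). After applying $\mathbf W$, we get $\mathcal B^-(\chi)$. Lower ranks do not contribute, by (V).

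Using the functional equations as well, we obtain
$$E=\mathcal M+\mathcal B^-\quad(\Re\chi\gg0),\qquad E=\mathcal M+\mathcal B^+\quad(\Re\chi\ll0).\tag{4.2}$$

*Step 2: truncation at one place.* Choose a finite place $v$ at which $\Psi$ has the factor $1_{M_m(\mathfrak o_v)}$. Let $\Psi_k$ be $\Psi$ times the indicator of $|\det\xi|_v\ge q_v^{-k}$, and mark the corresponding functions with the index $k$.

Then $\mathcal B_k^-=0$. By Lemma 5, $\mathcal M_k$ is holomorphic on all of $\Re\chi<m/2$. So (4.2) continues to
$$E_k=\mathcal M_k\quad(\Re\chi>\tfrac m2),\qquad E_k=\mathcal M_k+\mathcal B_k^+\quad(\Re\chi\le\tfrac12+\delta).\tag{4.3}$$

Replacing $\Psi(\xi)$ by $|g|^{-m/2}\Psi(g^{-1}\xi)$ replaces $x$ by $xg$ in every kernel. Write $L_v(\frac12,\pi)=\sum_jh_j(\pi_v)q_v^{-j/2}$, where $h_j$ is the complete symmetric polynomial in the Satake parameters. The function $\Psi_k$ is obtained from $\Psi$ by the spherical Hecke operator with Satake transform
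$$T_k(\pi)=L_v(\tfrac12,\pi)^{-1}\sum_{j\le k}h_j(\pi_v)q_v^{-j/2}.$$
Therefore $W_\pi(\Psi_k)=T_k(\pi)W_\pi(\Psi)$.

By (3.1), all Satake parameters satisfy $|\alpha|q_v^{-1/2}\le q_v^{-\delta}$ on $\Pi_m(\chi)\cup\Pi_m^+(\chi)$ when $\Re\chi\ge\frac12-\delta$. Hence $T_k\to1$ uniformly on these sets.

*Step 3: passage to the limit.* Fix a large $c$. The function $E_k-(E-\mathcal B^-)$ is holomorphic and of polynomial growth on the strip $\frac12\le\Re\chi\le c$. On the left edge, (4.3) bounds it by a polynomial in $|a|$, uniformly in $k$. On the right edge it equals $\mathcal M_k-\mathcal M$, which is $o(1)$ times such a polynomial. By the three lines theorem, it tends to zero inside the strip.

On the other hand, $E_k\to\mathcal M+\mathcal B^+$ for $\frac12<\Re\chi\le\frac12+\delta$. So $E=\mathcal M+\mathcal B^++\mathcal B^-$ there. Analytic continuation gives the full range. ∎

## 5. Rankin–Selberg functionals

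Let $P\subset G$ be the standard parabolic of type $(n,1)$. Let $U$ be its unipotent radical and $\bar U$ the opposite one. Constant terms are written $\phi_U,\phi_{\bar U}$. Let $\varphi$ be a cusp form in a cuspidal representation $\sigma$ of $H$. Its Whittaker function $W$ is taken for the character opposite to that of $W_\phi$.

**Lemma 8.** *Let $\phi\in\mathcal T_r$ be a function on $[G]$ in (a), and on $[H]$ in (b). Suppose that $|\alpha(t)|\ll t^c$ for some $c$ that is large in terms of $r$ and $\sigma$. Then*
$$\text{(a)}\quad\int_{[H]}(\phi-\phi_U)\,\varphi\,\alpha(|h|)\,dh=\int_{N_n(\mathbb A)\backslash H(\mathbb A)}W_\phi\,W\,\alpha(|h|)\,dh,$$
$$\text{(b)}\quad\int_{[H]}\phi\,\varphi\sum_{0\ne\xi\in F^n}\Phi(\xi h)\,\alpha(|h|)\,dh=\int_{N_n(\mathbb A)\backslash H(\mathbb A)}W_\phi\,W\,\Phi(\varepsilon_nh)\,\alpha(|h|)\,dh .$$
*All integrals converge absolutely. The right sides are continuous functionals of the Whittaker function $W_\phi\in\mathcal T_r$.*

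*Proof.* Let $P_n\subset H$ be the mirabolic subgroup. Fourier expansion along $U$ writes $\phi-\phi_U$ as the sum over $P_n(F)\backslash H(F)$ of the coefficient $\phi_{U,\psi}$. The sum in (b) runs over the same set. Unfold it, insert the Whittaker expansion of $\varphi$, and unfold again. We obtain an integral over $N_n(F)\backslash H(\mathbb A)$, and integration over $[N_n]$ gives the right side.

For convergence, write $h=uak$ and use the coordinates $a_i/a_{i+1}$ and $a_n$. By (3.2) and its proof, $W$ decays rapidly in the former, while $\phi_{U,\psi}$ and $W_\phi$ in (a), and $\Phi(\varepsilon_nh)$ in (b), decay rapidly in the latter. Every integral is therefore dominated by a product of integrals $\int_{\mathbb A^\times}\|t\|^{-b}|t|^{c'}d^\times t$, with $c'>1$ and $b$ arbitrarily large. These converge. ∎

Taking inverse transposes gives analogous statements for $\bar U$ and for $\sum_{\xi\neq0}\widehat\Phi(h^{-1}\xi)$, with $|\alpha(t)|\ll t^{-c}$. Call a functional *Whittaker-continuous* if it is a finite combination of the right sides of these formulas. Such functionals can be applied, one in each variable, to any two-variable Whittaker function in $\mathcal T_r$.

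**The integrals in $I$.** Put $g(t)=\int_{|h|=t}\phi\varphi$. Define $g_U,g_{\bar U}$ in the same way from the constant terms. Then
$$\ell(\phi)=\int_1^\infty(g-g_U)\frac{dt}t+\int_0^1(g-g_{\bar U})\frac{dt}t$$
is Whittaker-continuous and entire in the twist of $\sigma$.

Let $\phi$ be a cusp form or a cuspidal Eisenstein series, belonging to $\pi$. By the constant term formula [MW2, II.1.7], $g_U=g_{\bar U}=0$ unless $\pi=\tilde\sigma|\cdot|^\lambda\boxplus\mu$. In that case $g_U=c(\phi)t^{\lambda+1/2}$ and $g_{\bar U}=c'(\phi)t^{\lambda-1/2}$. Since $n\ge2$, the number $c(\phi)$ is the integral over $|h|=1$ of $\varphi$ times the inducing section. Hence the continued integral is
$$\int W_\phi W=\ell(\phi)-\frac{c(\phi)}{\lambda+\frac12}+\frac{c'(\phi)}{\lambda-\frac12},\tag{5.1}$$
with no polar terms for other $\pi$. The functionals $c,c'$ are also Whittaker-continuous: integrate $g_U-g_{\bar U}=(g-g_{\bar U})-(g-g_U)$ against suitable compactly supported functions.

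**The integrals in $J$.** Suppose that $\phi\varphi$ has central character $\mu$, and that $\mu=|\cdot|^{nw}$ on $\mathbb R_+$. Consider the mirabolic Eisenstein series
$$E(h,\Phi;\mu)=\int_{[G_1]}|zh|^{1/2}\sum_{\xi\ne0}\Phi(\xi zh)\,\mu(z)\,dz .$$
By Lemma 8(b), the continuation of $\int W_\phi W\,\Phi(\varepsilon_nh)|h|^{1/2}$ is the integral of $\phi\varphi E$ over $[H]$ modulo the centre. By Poisson summation, it equals
$$
\begin{aligned}
&\int_{|h|\ge1}\phi\varphi\,|h|^{1/2}\sum_{\xi\ne0}\Phi(\xi h)+\int_{|h|\le1}\phi\varphi\,|h|^{-1/2}\sum_{\xi\ne0}\widehat\Phi(h^{-1}\xi)\\
&\qquad+\Big(\frac{\widehat\Phi(0)}{w-\frac12}-\frac{\Phi(0)}{w+\frac12}\Big)\int_{|h|=1}\phi\varphi .
\end{aligned}\tag{5.2}
$$
The first two terms are Whittaker-continuous and entire. So is the last integral. To see this, take the Poisson formula for a function with $\Phi(0)=0$ and $\widehat\Phi(0)=1$, and integrate it against $\phi\varphi\,\alpha(|h|)$ with $\alpha$ compactly supported.

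**Consequences.** Formulas (5.1) and (5.2), written as functionals of Whittaker functions, also hold for the boundary kernels. They hold where (2.2) converges and $\Re s_1,\Re s_2$ are large, and they extend by holomorphy in the twist of $\rho$. This proves the continuation of $I$ and $J$.

Now let $\Re s$ be small. On the left of (2.3), $\Re\lambda$ is close to $0$ or $\pm\frac1{2n}$ in every polar term of (5.1). On the right, the same is true of $\Re w$ in (5.2). So no denominator is small. Moreover, $\zeta(\Phi_D,\mu^0|\cdot|^{it})$ decays rapidly in $t$, uniformly in normalized $\mu^0$. By tameness, all spectral integrals in (2.3) converge absolutely. They are holomorphic in $s$ and continuous in $\Psi$.

## 6. Proof of Theorem 1

Put $m=n+1$ and $\theta=\theta_\Psi$. We compute a regularized period of $\theta$ in two ways. By density, we may assume $\Psi=\Phi_A\otimes\Phi_B\otimes\Phi_C\otimes\Phi_D$. Until the last step, $s$ is generic.

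### 6.1. Regularization

We regularize by differential operators, in the spirit of Kudla–Rallis [KR]. For a kernel $k$ of moderate growth and $t\in\mathbb R_+^3$, put
$$k^\flat(t)=\int_{|z|=t_0}\int_{|x|=t_1}\int_{|y|=t_2}k(x,zy)\,\omega^0(z)\varphi_1^0(x)\varphi_2^0(y).$$
Here $x,y\in[H]$, and $z\in[G_1]$ is central in $G$. Write $\partial_j=t_j\,d/dt_j$. Let $\Omega$ be the region in which $|\Re s_0|<\epsilon$ and $\Re s_1,\Re s_2$ exceed a large constant.

Call $k$ *admissible* if, for some polynomial $p\ne0$, the function $p(-\partial)k^\flat$ and all its $\partial$-derivatives have absolutely convergent Mellin transforms on $\Omega$. In that case put
$$\mathfrak Mk(s)=p(s)^{-1}\int_{\mathbb R_+^3}\big(p(-\partial)k^\flat\big)(t)\,t^s\,d^\times t .$$
Integration by parts shows that $\mathfrak Mk$ is independent of $p$ and linear in $k$.

Call $k$ *negligible* if $p(-\partial)k^\flat=0$ for some $p\ne0$. Then $\mathfrak Mk=0$. This happens whenever $k^\flat$ is homogeneous under a one-parameter subgroup of $\mathbb R_+^3$.

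### 6.2. The $\mathrm{GL}_n$ side

For $z_1,z_2$ central in $H$, put
$$(z_A,z_B,z_C,z_D)=\Big(\frac{zz_2}{z_1},\ \frac{z_1}z,\ \frac1{zz_2},\ z\Big).$$
These coordinates have product $1$, and any three of them are free. Poisson summation in $B$ gives $\theta(z_1x,zz_2y)=\prod_j\vartheta_j(z_j)$, where
$$\vartheta_A(z)=\theta_{\Phi_A}(x,zy),\qquad\vartheta_B(z)=|zx|^{1/2}\sum_{\xi\in F^n}\widehat\Phi_B(\xi zx),$$
$$\vartheta_C(z)=|z^{-1}y|^{1/2}\sum_{\xi\in F^n}\Phi_C(\xi z^{-1}y),\qquad\vartheta_D(z)=|z|^{1/2}\sum_{\xi\in F}\Phi_D(\xi z).$$
For every Hecke quasi-character $\chi$, we have $\omega(z)\omega_1(z_1)\omega_2(z_2)=\prod_j\chi_j(z_j)$, where
$$(\chi_A,\chi_B,\chi_C,\chi_D)=(\chi,\ \chi\omega_1,\ \chi\omega_2^{-1},\ \chi\eta).$$

Let $(d_j)=(n^2,n,n,1)$. Up to rapidly decreasing errors, $\vartheta_j(z)$ equals $b_j|z|^{d_j/2}$ as $|z|\to\infty$, and a multiple of $|z|^{-d_j/2}$ as $|z|\to0$. Put $\vartheta_j'=\vartheta_j-b_j|z|^{d_j/2}$, and let $E_j$ be its continued Mellin transform on $[G_1]$.

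The function $E_j$ decays rapidly in vertical strips and in the discrete parameter of the character. Its only poles are simple ones at $|\cdot|^{\pm d_j/2}$. The residue at $|\cdot|^{-d_j/2}$ is $-b_j$. All bounds here are polynomial in $x,y$, and so are absorbed by the cusp forms. Define
$$\mathcal N(\chi)=\iint_{(\mathbb A^\times\backslash[H])^2}\varphi_1(x)\varphi_2(y)\prod_jE_j(\chi_j)\,dx\,dy .$$

Now expand $\prod_j(\vartheta_j'+b_j|z_j|^{d_j/2})$. There are three kinds of terms.

1. The product $\prod_j\vartheta_j'(z_j)$ is rapidly decreasing on $\prod z_j=1$. By Mellin inversion for $\vartheta'_A$, it contributes $\int_{\Re\chi=c}\mathcal N(\chi)\,d\chi$, with $c$ large.
2. A term with exactly one factor $b_j|z_j|^{d_j/2}$ becomes rapidly decreasing after applying $\prod_{i\ne j}((z_i\,d/dz_i)^2-d_i^2/4)$ to the other three factors. So it is admissible. Choose $\chi$ with $\chi_j=|\cdot|^{-d_j/2}$. The three remaining variables then separate, and the term contributes minus the residue of $\mathcal N$ at this $\chi$.
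3. A term with two such factors, indexed by $i$ and $j$, is homogeneous under $(z_i,z_j)\mapsto(tz_i,t^{-1}z_j)$. So it is negligible.

Residues are taken in $a$ along the lines $\chi|\cdot|^a$. We have shown that
$$\mathfrak M\theta=\int_{\Re\chi=c}\mathcal N\,d\chi-\sum_j\operatorname*{Res}_{\chi_j=|\cdot|^{-d_j/2}}\mathcal N .$$
This is meromorphic on $\mathbb C^3$. For small $\Re s$, move the contour to $\Re\chi_D=0$:
$$\mathfrak M\theta=\int_{\mathcal X}\mathcal N(\mu\eta^{-1})\,d\mu+\sum_j\Big(\operatorname*{Res}_{\chi_j=|\cdot|^{d_j/2}}-\operatorname*{Res}_{\chi_j=|\cdot|^{-d_j/2}}\Big)\mathcal N .\tag{6.1}$$

The four factors of $\mathcal N$ are
$$\mathcal E_{\Phi_A}(\chi;x,y),\qquad E(x,\widehat\Phi_B;\chi\omega_1),\qquad E(y,\Phi_C;\chi^{-1}\omega_2),\qquad\zeta(\Phi_D,\chi\eta).$$
By (5.2), $\mathcal N$ depends on the first factor only through $\mathbf W\mathcal E_{\Phi_A}(\chi)$, which is entire. So the residues with $j=A$ vanish. By Proposition 7, the integral in (6.1) and the two residues with $j=D$ add up to the double integral in (2.3).

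A residue with $j=B$ pairs $\mathcal E_{\Phi_A}(\chi;\cdot,y)$ with a twist of $\varphi_1$. Sums over singular matrices are orthogonal to cusp forms [GJ, §12]. So for large $\Re\chi$, and then by continuation, this pairing sees only $K_\tau(\Phi_A)$, where $\tau=\tilde\sigma_1|\cdot|^\lambda$ has central character $\chi$. The poles are at $\lambda=\pm\frac12$, and $da=n\,d\lambda$. The case $j=C$ is the same, with $\tau=\sigma_2|\cdot|^\lambda$. Together these residues give $n\mathcal R_\tau J(\tau)$.

Thus the continuation of $\mathfrak M\theta$ is the right side of (2.3).

### 6.3. The constant terms

Write
$$\theta=\theta_\Delta+\theta_{U\cdot}+\theta_{\cdot U}-\theta_{UU},$$
where the subscripts $U$ denote constant terms in the two variables. This defines $\theta_\Delta$.

By (4.1) and Lemma 8(a), $\theta_\Delta$ is admissible with $p=1$. Note that $\partial$-derivatives only change $\Psi$. Proposition 7 gives, on $\Omega$,
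$$\mathfrak M\theta_\Delta=\int_{\Pi_{n+1}^*(\omega)}I(\pi)\,d\pi .\tag{6.2}$$
Put
$$\pi_\lambda=\tilde\sigma_1|\cdot|^\lambda\boxplus\omega\omega_1|\cdot|^{-n\lambda},\qquad\pi'_\lambda=\sigma_2|\cdot|^\lambda\boxplus\omega\omega_2^{-1}|\cdot|^{-n\lambda}.$$
Eisenstein series formed from smooth sections continue meromorphically in spaces of uniform moderate growth. They are continuous in the section and regular on the unitary axis [La]. Hence $I(\pi_\lambda)$ and $I(\pi'_\lambda)$ are meromorphic in $(\lambda,s)$, by (5.1).

**Lemma 9.** *The kernel $\theta_{UU}$ is negligible. The kernels $\theta_{U\cdot}$ and $\theta_{\cdot U}$ are admissible, and*
$$\mathfrak M\theta_{U\cdot}=-\operatorname*{Res}_{\lambda=-1/2}I(\pi_\lambda),\qquad\mathfrak M\theta_{\cdot U}=\operatorname*{Res}_{\lambda=1/2}I(\pi'_\lambda).$$

*Proof.* In $\theta_{U\cdot}$, the matrices with zero last row give a term homogeneous under $(x,z)\mapsto(tx,tz)$. This term is negligible, and so is its constant term in $y$.

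Every other matrix is uniquely $\left(\begin{smallmatrix}A&B\\0&D\end{smallmatrix}\right)\gamma$, with $D\ne0$ and $\gamma\in P(F)\backslash G(F)$. The integral over $[U]$ turns the sum over $B$ into an integral. The singular $A$ are orthogonal to $\varphi_1$. We are left with $k(x,y)=\sum_\gamma\kappa(x,\gamma y)$, where
$$\kappa(x,y)=|x^{-1}y|^{m/2}\sum_{A\in H(F),\ D\in F^\times}\int_{\mathbb A^n}\Psi\Big(x^{-1}\begin{pmatrix}A&u\\0&D\end{pmatrix}y\Big)du .$$

Put $f(y)=\iint\kappa(x,zy)\omega(z)\varphi_1(x)\,dx\,dz$, integrating first over the fibres of $|x|$. After the substitution $x\mapsto zx$, this is an entire Godement–Jacquet integral in $A$ and a Tate integral in $D$. The latter converges for
$$\Re(s_0+ns_1)>\tfrac{1-n}2.\tag{6.3}$$
The function $f$ is a section of $\tilde\pi_{-1/2}$, whose $H$-component is $\sigma_1|\cdot|^{1/2}$.

On $\Omega$, apply Poisson summation in $A$, discarding singular matrices on both sides. The integrals and the sum over $\gamma$ then converge absolutely, by Godement's criterion. So the Mellin transform of $k^\flat$ in $(t_0,t_1)$ is
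$$g(t_2)=\int_{|y|=t_2}E(y,f)\,\varphi_2^0(y),$$
where $E(y,f)$ is the Eisenstein series of $f$. It decays rapidly in $\Im s_0,\Im s_1$, because $\partial_0,\partial_1$ only change $\Psi$.

By §5, $g_U$ and $g_{\bar U}$ are multiples of $t_2^{s_1+1}$ and $t_2^{s_1}$. The first fact shows that $\theta_{UU}$ is negligible. Both facts, with Lemma 8, show that $k$ is admissible with $p=(s_1+s_2)(s_1+s_2+1)$. They also show that $\mathfrak Mk$ is the continued integral $\int W_{E(\cdot,f)}W_2$.

It remains to identify $f$. Let $\kappa_\lambda$ be the kernel of $\pi_\lambda(\Psi)$ in the induced model, so that $K_{\pi_\lambda}$ is its Eisenstein series in both variables. Put $f_\lambda(y)=\int_{|x|=1}\kappa_\lambda(x,y)\varphi_1(x)$. By (5.1),
$$-\operatorname*{Res}_{\lambda=-1/2}I(\pi_\lambda)=\int W_{E(\cdot,f_{-1/2})}W_2 .$$

For large $\Re s_0$, the function $\int\kappa(x,zy)\omega(z)\,dz$ is the kernel of $\Psi|\cdot|^{m/2}$ on $U(\mathbb A)P(F)\backslash G(\mathbb A)$, with central character $\omega$. Since $P$ is not self-associate, Langlands's inner product formula [MW2, II.2.1] shows that the line $\pi_\lambda$ has the same Plancherel measure on this space as on $[G]$. Therefore
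$$\int_{|x|=t}\int_{[G_1]}\kappa(x,zy)\omega(z)\varphi_1(x)=\int_{\Re\lambda=\Re(s_1+s_0/m)}t^{\lambda+1/2}f_\lambda(y)\,\frac{d\lambda}{2\pi i}.$$
When this contour is $\Re\lambda=-\frac12$, condition (6.3) holds, and Mellin inversion gives $f=f_{-1/2}$. By analytic continuation, this equality holds throughout (6.3). The first formula follows.

For the second formula, use $\theta_\Psi(x,zy)=\theta_{\widehat\Psi}(y,z^{-1}x)$. Apply the first formula to $(\widehat\Psi,\omega^{-1},\varphi_2,\varphi_1)$, and then use (2.1). Passing to the contragredient replaces $\lambda$ by $-\lambda$, which accounts for the sign. ∎

### 6.4. Continuation to the centre

We continue (6.2) from $\Omega$ to small $\Re s$. By (5.1) and tameness, everything outside the lines $\pi_\lambda,\pi'_\lambda$ is continued by its own formula. This includes the boundary families, which contribute only finitely many polar terms.

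The two lines, which may coincide, are treated by a contour argument as in [JN, Y1]. The contour for $\pi_\lambda$ is $\Re\lambda=\Re(s_1+s_0/m)$. As $\Re s_1$ decreases, it crosses the pole $\lambda=\frac12$ from the right. The Eisenstein series and the Godement–Jacquet integral are regular near the contour. Indenting a compact part of the contour shows that the continuation gains $\operatorname{Res}_{\lambda=1/2}I(\pi_\lambda)$, which is meromorphic in $s$.

The contour for $\pi'_\lambda$ is $\Re\lambda=\Re(s_0/m-s_2)$. As $\Re s_2$ decreases, it crosses $\lambda=-\frac12$ from the left. The continuation gains $-\operatorname{Res}_{\lambda=-1/2}I(\pi'_\lambda)$.

These two residues and the two in Lemma 9 add up to $\mathcal R_\tau I(\tau\boxplus\omega\omega_\tau^{-1})$. So the continuation of $\mathfrak M\theta$ is also the left side of (2.3). This proves (2.3) for generic $s$.

Finally, on the cuspidal lines through $\tilde\sigma_1$ and $\sigma_2$, the only poles of $J$ near $\Re\lambda=\pm\frac12$ are those counted by $\mathcal R$. The poles of Tate's integral lie near $\Re\lambda=\pm\frac1{2n}$. Hence $\mathcal R_\tau J(\tau)$ is locally an integral over fixed contours, and so is holomorphic in $s$. The spectral integrals are holomorphic by §5. By (2.3), the remaining residue sum is holomorphic too. Cauchy's formula gives its continuity in $\Psi$ at non-generic $s$. ∎

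## 7. Proofs of the corollaries

We take $s$ purely imaginary, so that $\omega,\sigma_1,\sigma_2$ are arbitrary unitary data.

### Proof of Corollary 2

A compactly supported cusp form on $G(F_{v_0})$ annihilates every properly induced representation. So only cuspidal $\pi$ remain on the left of (2.3). On the right, the substitution $y\mapsto\varpi y$ gives
$$J(\tau;\Psi_\varpi)=(\omega_2\omega_\tau^{-1})(\varpi)\,Q^{-n/2}J(\tau;\Psi).$$
The terms on the right therefore contribute as follows.

- The integral over $\mathcal X$ is $O(Q^{-n/2})$, by absolute convergence.
- The point $\mu=|\cdot|^{1/2}$ gives the term with $c_3$.
- The point $\mu=|\cdot|^{-1/2}$ and the residues at $\lambda=-\frac12$ are $O(Q^{-(n+1)/2})$.
- The residues at $\sigma_2|\cdot|^{1/2}$ and $\tilde\sigma_1|\cdot|^{1/2}$ give $\mathcal A+\mathcal A'\cdot(\omega_1\omega_2)(\varpi)$, with $\mathcal A,\mathcal A'$ independent of $\mathfrak q$.

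If $\sigma_2\cong\tilde\sigma_1$, replace $\sigma_1$ by $\sigma_1|\cdot|^w$ in the last item and let $w\to0$. Then $\mathcal A$ and $\mathcal A'$ have at most simple poles, with opposite residues. The limit is $c_1\log Q+c_2$, with $c_1=n\operatorname{Res}_{w=0}\mathcal A$. ∎

### Proof of Corollary 3

After twisting, we may assume $\nu=1$. Replacing $\sigma_2$ by $\tilde\sigma_2$ and taking a complex conjugate, we may replace the third factor by $\Lambda(\frac12,\tilde\pi\times\sigma_2)$.

The zeta integrals in $I(\pi)$ are holomorphic multiples of the completed $L$-functions [GJ, JPSS, J]. By Corollary 2, it suffices to find data with $\mathrm{MT}\gg1$ for large $Q$, and with $\Psi_{v_0}$ selecting $\pi_*$.

For factorizable data, (5.2) and the unramified computations give
$$\mathcal A=L^S(1,\sigma_2)\,L^S(1,\sigma_1\times\sigma_2)\,L^S(\tfrac{n+1}2,\omega\omega_1)\prod_{v\in S}\mathcal A_v,$$
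up to a non-zero constant. Here, with $f_v=\Psi_v|\cdot|^{(n+1)/2}$ and all groups taken over $F_v$,
$$\mathcal A_v=\int_{N_n\backslash H}W_1(x)|x|\int_H\int_{F_v^\times}\int_{F_v^n}f_v\begin{pmatrix}y&u\\0&z\end{pmatrix}\psi(\varepsilon_nxu)\,W_2(xy)\,(\omega\omega_1)(z)\,du\,d^\times z\,dy\,dx .$$
The three $L$-factors do not vanish, and the second has a simple pole exactly when $\sigma_2\cong\tilde\sigma_1$ [JS, Sh].

For $v\in S$ with $v\ne v_0$, take $\Phi_A,\Phi_D$ to be approximate identities at $1$, and take $\Phi_C(0)=1$. Then $\mathcal A_v$ approximates the local Rankin–Selberg integral of $W_1,W_2,\widehat\Phi_B$ at $1$. That integral converges and is non-zero for suitable data [JS].

At $v_0$, take $W,W'$ in the $\psi$-Whittaker model of $\pi_*$, and put
$$f_{v_0}(g)=\langle\pi_*(g^{-1})W,W'\rangle\,1_{0\le v_0(\det g)\le n}.$$
This is a compactly supported cusp form. The function $f^\omega(g)=\int f_{v_0}(zg)\omega(z)\,d^\times z$ is a positive multiple of the matrix coefficient. By Schur orthogonality, only $\pi$ with $\pi_{v_0}\cong\pi_*$ contribute.

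In $\mathcal A_{v_0}$, substitute $(x,y,u)\mapsto(z^{-1}x,zy,zu)$, and then $(y,u)\mapsto(x^{-1}y,x^{-1}u)$. This gives
$$\mathcal A_{v_0}=\iint_{(N_n\backslash H)^2}\Big(\int_{N_{n+1}}f^\omega(x^{-1}uy)\psi(u)\,du\Big)W_1(x)W_2(y)\,dx\,dy .$$
The inner integral is a non-zero constant times $W(x)\overline{W'(y)}$ [LM, §4]. By the Kirillov model, the restrictions of $W,W'$ to $H$ can be arbitrary elements of $C_c^\infty(N_n\backslash H,\psi)$. So we can arrange $\mathcal A_{v_0}\ne0$. Then $c_1\ne0$, which settles the case $\sigma_2\cong\tilde\sigma_1$.

If $\sigma_2\not\cong\tilde\sigma_1$, strong multiplicity one gives a place $v_1\notin S$ at which their Satake parameters differ. Replace $\Phi_{A,v_1}$ by a spherical Hecke function that acts by $1$ on the spherical vector of $\sigma_{2,v_1}|\cdot|^{1/2}$ and annihilates $\tilde\sigma_{1,v_1}|\cdot|^{1/2}$. Add $v_1$ to $S$. Then $c_2=0$ and $c_1\ne0$. ∎

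## References

- [B] J. Bernstein, *On the support of Plancherel measure*, J. Geom. Phys. 5 (1988).
- [BJN] V. Blomer, S. Jana, P. Nelson, *Local integral transforms and global spectral decomposition*, Geom. Funct. Anal. 35 (2025).
- [DJN] J. Dobrowolski, S. Jana, R. Nunes, *Regularized spectral expansion of a Rankin–Selberg period and moments*, arXiv:2609.01358.
- [GJ] R. Godement, H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260 (1972).
- [HK] P. Humphries, R. Khan, *$L^p$-norm bounds for automorphic forms via spectral reciprocity*, arXiv:2208.05613.
- [J] H. Jacquet, *Archimedean Rankin–Selberg integrals*, Contemp. Math. 489 (2009).
- [JN] S. Jana, R. Nunes, *Spectral reciprocity for GL(n) and simultaneous non-vanishing of central L-values*, arXiv:2111.02297.
- [JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).
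- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).
- [K] C.-H. Kwan, *Spectral moment formulae for GL(3)×GL(2) L-functions I*, Algebra Number Theory 18 (2024).
- [KR] S. Kudla, S. Rallis, *A regularized Siegel–Weil formula: the first term identity*, Ann. of Math. 140 (1994).
- [La] E. Lapid, *A remark on Eisenstein series*, Progr. Math. 258 (2008).
- [LM] E. Lapid, Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, J. Number Theory 146 (2015).
- [LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66.2 (1999).
- [Mi] X. Miao, *Spectral reciprocity for the product of Rankin–Selberg L-functions*, arXiv:2110.11529.
- [Mo] Y. Motohashi, *An explicit formula for the fourth power mean of the Riemann zeta-function*, Acta Math. 170 (1993).
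- [MV] P. Michel, A. Venkatesh, *The subconvexity problem for $\mathrm{GL}_2$*, Publ. Math. IHÉS 111 (2010).
- [MW1] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. École Norm. Sup. 22 (1989).
- [MW2] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge University Press (1995).
- [N] P. Nelson, *Eisenstein series and the cubic moment for PGL(2)*, arXiv:1911.06310.
- [Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).
- [W1] H. Wu, *On Motohashi's formula*, arXiv:2001.09733.
- [W2] H. Wu, *On a generalization of Motohashi's formula*, arXiv:2310.08236.
- [Y1] L. Yang, *Relative trace formula and L-functions for GL(n+1)×GL(n)*, arXiv:2303.02225.
- [Y2] L. Yang, *Spectral reciprocity: a Fourier-analytic approach*, arXiv:2512.03305.
- [Y3] L. Yang, *A non-split Motohashi formula for toric periods over number fields*, arXiv:2610.22728.
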